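\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sha}{\mathcal{A}}
\newcommand{\shc}{\mathcal{C}}
\newcommand{\shl}{\mathcal{L}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\sht}{\mathcal{T}}
\newcommand{\shw}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\uQ}{\underline{Q}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\hh}{[[\hbar]]}
\newcommand{\hl}{((\hbar))}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
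\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\title{Convergence of the canonical quantization\\ of compact complex symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every compact complex symplectic manifold, K\"ahler or not, the canonical quantization of Polesello and Schapira converges: it is the Taylor expansion of a holomorphic family of finite-dimensional curved $A_\infty$-algebras over a disc in the $\hbar$-plane. More generally, a quantization converges if and only if its characteristic class does, and its convergent model is then unique.
\end{abstract}

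\tableofcontents

\section{Introduction}

Pietro Polesello and Pierre Schapira \cite[Theorem 9.1]{PS} proved that every complex symplectic manifold $(X,\omega)$ carries a canonical stack of WKB-modules. In a Darboux chart with coordinates $(z;u)$, series in $\hbar=\tau^{-1}$ with holomorphic coefficients are multiplied by the rule
\begin{equation}\label{eq:leib}
f\star g=\sum_{I}\frac{\hbar^{|I|}}{I!}\,\partial_u^If\,\partial_z^Ig .
\end{equation}
These algebras need not glue, but their categories of modules do. The resulting stack is linear over the field $\mathbf{k}$ of Laurent series whose $j$-th coefficient is $O(C^jj!)$, and it has a formal version over $\C\hl$. In neither version can $\hbar$ be given a numerical value. Within a chart the factorial cannot be avoided: at the origin, $(1-u)^{-1}\star(1-z)^{-1}$ equals $\sum j!\,\hbar^j$.

In this paper we prove that the divergence can be removed globally when $X$ is compact. Given a large number $r$, we consider the finite-dimensional space $A$ spanned by the $(0,*)$-eigenforms of the Laplacian with eigenvalue below a suitable bound. A quantization of $X$ is encoded by a curved $A_\infty$-structure $m_k\colon A^{\otimes k}\to A\hh$, $k\geq0$, defined up to isomorphism, which we call a \emph{model}. Complexes of coherent modules are obtained from the matrix solutions $b$ of norm less than $r$ of the equation $\sum m_k(b,\dots,b)=0$. Each such complex appears, as a direct summand, once $r$ is large enough.

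Our main result, Theorem \ref{th:main}, says that \emph{the canonical quantization has a model in which all the $m_k$ are holomorphic on one disc $|\hbar|<\rho$ and satisfy $\|m_k(\hbar)\|\leq Cr^{-k}$ there}. Neither the quantization nor its parameter $\hbar$ is modified. The theorem also settles the question for the other quantizations. Each has a characteristic class $\kappa\in H^2(X;\C)\hl$, equal to $\pm[\omega]\hbar^{-2}$ for the canonical one, and \emph{a convergent model exists exactly when $\kappa$ is a convergent series}. That model is unique up to convergent isomorphism. For small numerical $\hbar\neq0$, its Hochschild cohomology has the Betti numbers of $X$.

There are two difficulties. The first is that the Gerstenhaber bracket loses a derivative, so that solving the Maurer--Cartan equation order by order gives only factorial bounds. From a resolution of the diagonal of $X$ we construct a parametrix of the Hochschild complex whose commutators with derivations are bounded, and this removes the loss. The second is that a particular formal solution must be shown to converge, on a deformation space which may be singular. We characterize this solution by its noncommutative period, which is $\exp(\pm[\omega]/\hbar)$ in the canonical case. Once $\hbar$ is inverted, the period map is an immersion on every compact $X$, with no Hodge theory needed. Newton's method, applied to the Maurer--Cartan equation and the period equation together, then gives the theorem.

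Formal quantizations were constructed and classified in great generality in \cite{Ko,NT,BGNT,CH}, and algebroids over $\mathbf k$ were classified in \cite{Po}. The problem of actual deformations was raised by Kontsevich \cite{Ko}. He observed that his algebraic substitute, semi-formal quantization, does not apply to projective symplectic manifolds. For quadratic Poisson brackets he conjectured convergence and asked whether the quantization map can be described by periods; our method follows this suggestion. Non-formal quantizations are known for complex tori (\cite{Bl2,AB}, after the formal theory of \cite{BBP}) and for certain torus fibrations \cite{CLLSY}. Non-formal deformations of categories of K3 surfaces are obtained from moduli of sheaves in \cite{MM}. We know of no earlier convergence theorem for the canonical quantization of a general compact symplectic manifold.

Several of our tools are borrowed. The use of curved Dolbeault algebras for non-formal deformations is Block's \cite{Bl}. Exponential estimates for homotopy transfer go back to Kuranishi and Fukaya \cite{Fu}. We use noncommutative differential forms as in \cite{KoS}, a version of Getzler's Gauss--Manin connection \cite{Ge}, and periods in the spirit of Barannikov \cite{Ba}. The class $\kappa$ is the one introduced by Deligne \cite{De} for real manifolds.

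Section \ref{s:dol} attaches a curved Dolbeault algebra and the class $\kappa$ to a quantization.

Section \ref{s:fin} introduces the space $A$, and Section \ref{s:hoch} constructs the parametrix.

Section \ref{s:mod} defines models and relates them to coherent modules.

Sections \ref{s:forms} and \ref{s:per} construct and compute the period.

Section \ref{s:conv} proves the convergence theorem.

\section{Notations}

Throughout, $(X,\omega)$ is a compact connected complex symplectic manifold of complex dimension $n>0$. We denote by $\sha_X$ the sheaf of smooth $(0,*)$-forms and by $\sha$ its global sections. For such a form $f$ we write $\int f$ for $\int_Xf\wedge\omega^{n/2}$.

Commutators are graded and the Koszul rule is in force. Signs which play no role are written $\pm$. The norm of an element of a graded space is the sum of the norms of its homogeneous components.

We set $\K=\C\hl$ and denote by $\C\{\hbar\}$ the ring of convergent series. The \emph{order} of a series is its $\hbar$-adic valuation. For $f=\sum f_j\hbar^j$ with coefficients in a normed space, we put $\|f\|_\rho=\sum\|f_j\|\rho^j$. The series is \emph{convergent} if this is finite for some $\rho>0$.

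A \emph{cohesive module} on a complex manifold $Y$ is a module $E\otimes\sha_Y$, where $E$ is a smooth graded bundle of finite rank, with a flat $\db$-superconnection. We use the following facts from \cite{Bl} (see also \cite{BSW}).
\begin{enumerate}
\item[(B1)] Locally, a cohesive module is isomorphic to the Dolbeault complex of a bounded complex of holomorphic bundles.
\item[(B2)] For compact $Y$, their homotopy category is $D^b_{\rm coh}(\sho_Y)$.
\item[(B3)] A closed morphism whose part of form degree $0$ is a quasi-isomorphism on every fibre is a homotopy equivalence.
\end{enumerate}

\section{Quantizations and Dolbeault algebras}\label{s:dol}

\begin{definition}
Let $(U_i)$ be a finite covering by Darboux charts, and let $\shw_i$ be $\sho_{U_i}\hh$ with the product \eqref{eq:leib}. A \emph{quantization} of $X$ consists of $\C\hh$-algebra isomorphisms $\Phi_{ij}\colon\shw_j\to\shw_i$ on $U_{ij}$ and sections $P_{ijk}$ of $\shw_i$ on $U_{ijk}$, congruent to ${\rm id}$ and $1$ modulo $\hbar$, such that
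\[
\Phi_{ij}\Phi_{jk}=\Ad(P_{ijk})\Phi_{ik},\qquad P_{ijk}P_{ikl}=\Phi_{ij}(P_{jkl})P_{ijl}.
\]
\end{definition}

This is an effective lien in the language of \cite{PS}, and it defines a stack of modules. The $\Phi_{ij}$ are series of differential operators \cite[\S2.2]{KS}.

The operator $\vartheta=\hbar^2\partial_\hbar+\hbar\,u\cdot\partial_u$ is a derivation of $\shw_i$. Adjoin a variable $t$ with $[t,\cdot]=\vartheta$. The \emph{canonical} quantization is formed by the formal operators of order $\leq 0$ in the lien of \cite[\S9]{PS}; inverting $\hbar$ gives back the formal version of the stack constructed there. By \cite[\S\S8--9]{PS}, its $\Phi_{ij}$ extend to $\shw_j[t]\to\shw_i[t]$, and
\begin{equation}\label{eq:can}
\Phi_{ij}(t)-t\in\shw_i,\qquad \Phi_{ij}\Phi_{jk}(t)=\Ad(P_{ijk})\Phi_{ik}(t)+c_{ijk},
\end{equation}
where $(c_{ijk})$ is a $\C$-valued cocycle of class $-[\omega]$.

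The next construction is standard (compare \cite{BGNT,CH}). Holomorphic differential operators act on $(0,*)$-forms, so \eqref{eq:leib}, $\vartheta$ and the $\Phi_{ij}$ extend to $\sha_{U_i}\hh$. Since sheaves of smooth sections have no higher \v Cech cohomology, each of the following equations can be solved order by order.

First solve $\Phi_{ij}(\gamma_{jk})\gamma_{ij}=P_{ijk}\gamma_{ik}$ with smooth $\gamma_{ij}\equiv1$. Then $\Ad(\gamma_{ij}^{-1})\Phi_{ij}$ is a cocycle. Write it as $\Psi_i^{-1}\Psi_j$, where $\Psi_i\equiv{\rm id}$ is a series of operators in the holomorphic derivatives with smooth coefficients, and $\Psi_i(1)=1$. The $\Psi_i$ carry the local products to one product $\star$ on $\sha_X\hh$. Put $g_{ij}=\Psi_i(\gamma_{ij})$ and $\dd_i=\Psi_i\db\Psi_i^{-1}$. As $\db P_{ijk}=0$, the forms $g_{ij}^{-1}\star\dd_ig_{ij}$ form a cocycle, which we write as $\beta_j-\beta_i$ with $\beta_i\equiv 0$. Then $\dd=\dd_i-[\beta_i,\cdot]$ and $\mathsf f=-\dd\beta_i-\beta_i\star\beta_i$ do not depend on $i$.

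We call the curved differential graded algebra $(\sha_X\hh,\star,\dd,\mathsf f)$ the \emph{Dolbeault algebra} of the quantization. For a generic noncommuting element $\alpha$ of degree $1$, set
\[
\mm(\alpha)=\mathsf f+\dd\alpha+\alpha\star\alpha .
\]
On $U_i$, the substitution $\alpha\mapsto\Psi_i^{-1}(\alpha-\beta_i)$ turns this into $\db\alpha+\alpha\star\alpha$ with the product \eqref{eq:leib}. We call this the \emph{flat gauge}.

Let $\shl$ be the sheaf of Hochschild cochains $\sha_X[1]^{\otimes k}\to\sha_X[1]$, $k\geq0$, which are polydifferential operators in the holomorphic derivatives with coefficients in $\sha_X$. We regard a cochain $\phi$ as the vector field $\alpha\mapsto\phi(\alpha)=\phi(\alpha,\dots,\alpha)$. The vector field $\uQ\colon\alpha\mapsto-\mm(\alpha)$ has square zero, and $\delta=[\uQ,\cdot]$ is the Hochschild differential of $\shl\hh$. At $\hbar=0$, by the Hochschild--Kostant--Rosenberg theorem, antisymmetrization is a quasi-isomorphism
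\begin{equation}\label{eq:hkr}
\textstyle\bigoplus_k\sha_X\otimes\Lambda^kT_X[1-k]\to\shl .
\end{equation}

\begin{lemma}\label{l:loc}
The constant cochain $1$ generates $\mathcal H^{-1}(\shl\hh)\simeq\C\hh_X$. The other cohomology sheaves are killed by $\hbar$.
\end{lemma}

\begin{proof}
Work on a polydisc, in the flat gauge. By \eqref{eq:hkr} and homological perturbation, the complex is homotopy equivalent to the space of series of holomorphic polyvector fields with a differential $\hbar(\pm d_\pi+O(\hbar))$, where $d_\pi$ is the Poisson differential. Since $\omega$ identifies $d_\pi$ with the de Rham differential, the Poincar\'e lemma gives the result.
\end{proof}

Hence $H^k(\Gamma(X;\shl)\hl)\simeq H^{k+1}(X;\K)$.

\begin{definition}
The \emph{characteristic class} $\kappa\in H^2(X;\K)$ is the class of the cocycle $\partial_\hbar\mm$.
\end{definition}

Gauge transformations of $\mm$ do not change $\kappa$. The derivation $\vartheta_i=\Psi_i\vartheta\Psi_i^{-1}$ commutes with $\dd_i$. Applying it to $\mm(\alpha)=\dd_i(\alpha-\beta_i)+(\alpha-\beta_i)^{\star2}$, we get on $U_i$
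\begin{equation}\label{eq:xi}
\hbar^2\partial_\hbar\mm=\delta\xi_i,\qquad\text{where }\ \xi_i(\alpha)=\vartheta_i(\alpha-\beta_i)-\hbar^2\partial_\hbar\alpha .
\end{equation}

\begin{proposition}\label{p:can}
For the canonical quantization, $\kappa=\pm[\omega]\hbar^{-2}$.
\end{proposition}

\begin{proof}
On $U_i$, adjoin $t_i$ to the Dolbeault algebra, with $[t_i,\cdot]=\vartheta_i$ and $\dd_it_i=0$. Then $\dd t_i+[\alpha,t_i]=-\vartheta_i(\alpha-\beta_i)$. The isomorphism $\Ad(g_{ij}^{-1})\Psi_i\Phi_{ij}\Psi_j^{-1}$ is the identity on $\sha_X\hh$, commutes with $\dd$, and sends $t_j$ to $t_i+\eta_{ij}$ for a series of functions $\eta_{ij}$. Thus $\xi_i-\xi_j=\delta\eta_{ij}$. By \eqref{eq:can}, $\eta_{ij}+\eta_{jk}-\eta_{ik}=c_{ijk}$. Together with \eqref{eq:xi}, this shows that $\hbar^2\partial_\hbar\mm$ and $\pm(c_{ijk})$ are cohomologous in the \v Cech complex of $\shl\hh$.
\end{proof}

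\section{Reduction to a finite-dimensional space}\label{s:fin}

In this section and in the first half of the next one, $\hbar=0$. We write $(y,z)$ for a point of $X\times X$ and $\Delta$ for the diagonal embedding.

\begin{lemma}\label{l:ker}
There are a finite-dimensional graded space $W$ and a cohesive module $P=(W\otimes\sha_{X\times X},\db+b)$ having a direct summand $P_0$ with an $\sha_{X\times X}$-linear quasi-isomorphism $\epsilon\colon P_0\to\Delta_*\sha_X$.
\end{lemma}

\begin{proof}
By (B2), $\sho_\Delta$ is represented by some $P_0$. By (B1), the complex of $\sha_{X\times X}$-linear maps $P_0\to\Delta_*\sha_X$ computes ${\rm RHom}(\sho_\Delta,\sho_\Delta)$. This gives $\epsilon$. For any smooth bundle $E$ with a $(0,1)$-connection $\db_E$, the matrix $\left(\begin{smallmatrix}\db_E&1\\-\db_E^2&-\db_E\end{smallmatrix}\right)$ makes $E\oplus E[1]$ a cohesive module. Adding such modules to $P_0\oplus P_0[1]$, we make the bundles trivial in all degrees but the last. The last one is then stably trivial, because the total class in topological $K$-theory is zero. One more addition makes it trivial.
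\end{proof}

We extend $\epsilon$ by zero to $P$.

\begin{notation}\label{n:main}
Fix a Hermitian metric for which $\omega^{n/2}$ has constant length, with Dolbeault Laplacian $\Box$, and an integer $s>n$. On $\sha$ we use the Sobolev norm $c\|(1+\Box)^{s/2}f\|_{L^2}$, where $c$ is chosen to make it submultiplicative.

For an $\End W$-valued form $f$ on $X\times X$, let $\|f(y)\|$ be the projective tensor norm on $(\End W\otimes\Lambda^{0,*}_y)\otimes\sha$. Put $\|f\|=\sup_y\|f(y)\|+\sup_y\|\db_yf(y)\|$. This norm is also submultiplicative. Choose
\[
r_0=6\|b\|+1,\qquad R\geq2r_0,\qquad\lambda\geq(16R)^2 .
\]
Let $\Pi$ be the spectral projector of $\Box$ for $[0,\lambda]$, and set
\[
A=\im\Pi,\qquad G=\db^*\Box^{-1}(1-\Pi).
\]
Then $[\db,G]=1-\Pi$ and $G^2=G\Pi=\Pi G=0$. Moreover $\Pi$ and $\db G$ have norm at most $1$, and $\|G\|\leq1/(16R)$. On $X\times X$, the operators $\Pi$ and $G$ act in $z$.
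\end{notation}

A \emph{series} with values in a graded normed space $E$ is a sum $f=\sum_{k\geq0}f_k$, where $f_k$ is a $k$-linear map from $A[1]$ to $E$. With operator norms, put
\[
\|f\|_r=\sum\|f_k\|r^k,\qquad|f|_r=\sum(k+1)\|f_k\|r^k .
\]
For $1\leq r<r'\leq 2R$ we have the Cauchy estimate $|f|_r\leq C(r'-r)^{-1}\|f\|_{r'}$. Let $T(E)$ be the graded space of series with $\|f\|_r<\infty$ for all $r<R$. If $E$ is a Fr\'echet space, we require this for each seminorm. The space $T=T(\C)$ is an algebra under concatenation. By the Sobolev embedding theorem, $T(\sha)$ is the space of smooth $T$-valued $(0,*)$-forms.

The identity of $A$ is a series $x\in T(A)$ of degree $1$, and $f=\sum f_k(x,\dots,x)$. Let $\g$ be the Lie algebra of derivations $\nu$ of $T$, identified with $T(A)[1]$ by $\nu\mapsto\nu x$ and normed accordingly. For $r\geq1$,
\begin{equation}\label{eq:der}
\|\nu f\|_r\leq\|\nu\|_r\,|f|_r .
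\end{equation}
A derivation $Q$ of degree $1$ with $Q^2=0$ is a curved $A_\infty$-structure on $A$, through $Qx=-\sum m_k(x,\dots,x)$.

\begin{remark}\label{r:smooth}
The fixed point equations below are solved in the norms of Notation \ref{n:main}, but their solutions are smooth. In $z$, this is because $G$ gains a derivative. In $y$, replace each supremum by $\sum_{j\leq k}t^j\sup\|\nabla_y^j\,\cdot\,\|/j!$. This gives a submultiplicative norm which, for small $t$, is as close as we wish to the original one on the given data. So the same contraction argument gives a solution of class $C^k$.
\end{remark}

\begin{lemma}\label{l:a}
The equation $a=x-G(a^2)$ has a unique solution $a\in T(\sha)$ with $\|a\|_{2R}\leq4R$. The derivation $Q_0$ given by $Q_0x=-\Pi(\db a+a^2)$ satisfies
\[
Q_0a+\db a+a^2=0,\qquad Q_0^2=0 .
\]
\end{lemma}

\begin{proof}
The right-hand side of the first equation is a contraction of the ball in question. We have $Ga=0$ and $G(\db a+a^2)=0$, so $e=Q_0a+\db a+a^2$ satisfies $\Pi e=Ge=0$. The Bianchi identity gives $(\db+\ad a)e=-Q_0(\db a+a^2)$. Applying $G$, we get $e+G[a,e]=0$. Since $\|G\ad a\|\leq1/2$, it follows that $e=0$. The same identity then gives $Q_0^2a=0$, and $Q_0^2x=0$ follows by applying $\Pi$.
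\end{proof}

Let $\shc=T(\sha)$, with the differential $D=Q_0+\db+\ad a$, and let $\delta_0=[Q_0,\cdot]$ on $\g$.

\begin{lemma}\label{l:tan}
The map $I\colon\g[-1]\to\shc$, $\nu\mapsto\nu a$, is a homotopy equivalence. The chain map $J=\Pi(1+\ad a\circ G)^{-1}$ satisfies $JI=1$.
\end{lemma}

\begin{proof}
Applying $\nu$ to the equations of Lemma \ref{l:a} gives $(\delta_0\nu)a=D(\nu a)$ and $\nu a=(1+G\ad a)^{-1}\nu x$. Thus $I$, $J$ and the homotopy $G(1+\ad a\circ G)^{-1}$ are the maps given by the homological perturbation lemma, for the contraction $(\Pi,G)$ and the perturbation $\ad a$ of $Q_0+\db$. The Neumann series converge because $\|G\|\,\|\ad a\|\leq1/2$.
\end{proof}

This proof applies to derivations with values in any differential $T$-bimodule for which the last inequality holds.

\begin{lemma}\label{l:gauge}
After a gauge transformation of $P$, we have $Gb=0$ and $\|b\|\leq r_0$. The substitution $x\mapsto\Pi b$ then defines an algebra morphism $\sigma\colon T\to\End W\otimes\sha$, with values in forms in $y$, such that $\sigma(a)=b$ and $\sigma Q_0=\db_y\sigma$.
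\end{lemma}

\begin{proof}
On $X\times X$ we have $\|\db G\|\leq2$ and $\|G\|\,\|b\|\leq1/192$. Hence the map
\[
f\mapsto gbg^{-1}+(\db Gf)(1-g^{-1}),\qquad g=1+Gf,
\]
is a contraction of the ball $\|f\|\leq2\|b\|$. At its fixed point, $b'=gbg^{-1}-(\db g)g^{-1}$ equals $f-\db Gf$. So $Gb'=0$ and $\|b'\|\leq6\|b\|$. Flatness gives $b'=\Pi b'-G(b'^2)$, and also $g=1+G(gb-b'g)$. These equations give smoothness in $z$.

Now rename $b'$ as $b$. For a $k$-linear $f_k$ we have
\begin{equation}\label{eq:sig}
\|\sigma f_k\|_{C^j}\leq C_j(k+1)^jr_0^k\|f_k\| ,
\end{equation}
so $\sigma$ is well defined. Both $b$ and $\sigma(a)$ solve $f=\Pi b-G(f^2)$ with $\|f(y)\|\leq4R$, so they are equal. Finally $\sigma(Q_0x)=-\Pi(\db_zb+b^2)=\db_y\sigma(x)$.
\end{proof}

\section{The Hochschild complex}\label{s:hoch}

Let $\sht$ be the sheaf of smooth $T$-valued $(0,*)$-forms on $X\times X$, with the differential
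\[
\psi\mapsto(Q_0+\db)\psi+a(y)\psi-(-1)^{|\psi|}\psi\,a(z).
\]
The global sections of its restriction to the diagonal form the complex $\shc$.

\begin{lemma}\label{l:eta}
There is a cocycle $\eta\in\Gamma(P_0\otimes\sht)$ of degree $0$ such that $\epsilon\eta$ is cohomologous to $1$ in $\shc$.
\end{lemma}

\begin{proof}
The sheaves are fine. So it suffices to show that $\epsilon\otimes1\colon P_0\otimes\sht\to\Delta_*\Delta^*\sht$ is locally a quasi-isomorphism.

We first put $a$ in a normal form, as in the proof of (B1). In local coordinates write $a=d\bar z_1\,a'+a''$, with $a'$ and $a''$ free of $d\bar z_1$. On a small disc, solve $\partial g/\partial\bar z_1=-a'g$ by the Neumann series of the Cauchy--Green operator, in the Banach algebra defined by $\|\cdot\|_r$ for some $r\in(R,2R)$. Then $g$ is invertible, and $g^{-1}ag+g^{-1}(Q_0+\db)g$ does not contain $d\bar z_1$. By flatness it is holomorphic in $z_1$. Repeat with $z_2,\dots,z_n$, decreasing $r$ a little each time. We end with a holomorphic $T$-valued function in place of $a$.

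Thus $\sht$ is locally the Dolbeault resolution of a complex of holomorphic $T$-valued functions with an $\sho$-linear differential. By (B1) we may replace $(P_0,\epsilon)$, up to homotopy, by the Dolbeault resolution of the Koszul complex of $y-z$ with its augmentation. The augmented Dolbeault and Koszul complexes have finite length, and they are exact for functions with values in a Fr\'echet space. The result follows.
\end{proof}

From now on $r$ ranges over a compact subinterval of $(r_0,R)$. Constants may depend on this interval and on $\lambda$, but not on $r$ or on the cohomological degree.

\begin{definition}
An operator $S\colon T(E)\to T(E')$ is \emph{tame} if, for each seminorm on $E'$, there are a seminorm on $E$ and a constant $C$ such that
\[
\|Sf\|_r\leq C\|f\|_r,\qquad\|[\nu,S]f\|_r\leq C\|\nu\|_r\|f\|_r\quad(\nu\in\g).
\]
Here $\nu$ acts on $T(E)$ and $T(E')$ as a derivation.
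\end{definition}

Unlike \eqref{eq:der}, the second inequality loses no derivative of $f$. Composites of tame operators are tame. So are the operators induced by continuous maps $E\to E'$, and multiplication by a fixed series. The operator $(1+G\ad a)^{-1}$ is bounded in all Sobolev norms, since $G$ gains a derivative. Its commutator with $\nu$ is $\pm(1+G\ad a)^{-1}G\ad(\nu a)(1+G\ad a)^{-1}$. Hence $I$ is tame, and so is $J$.

\begin{proposition}\label{p:par}
{\rm(i)} There is a tame operator $h_0$ on $\g$ such that $K_0=1-[\delta_0,h_0]$ is bounded from $\|\cdot\|_r$ to $\|\cdot\|_{r'}$ for all $r,r'\in(r_0,R)$.

{\rm(ii)} The map $\Gamma(X;\shl)[-1]\to\shc$, $\phi\mapsto\phi(a)$, is a quasi-isomorphism.
\end{proposition}

\begin{proof}
(i) Consider $M=T(W\otimes\sha)$, with forms in $y$ and the differential $Q_0+\db_y+a(y)$. Let $T$ act on the right by multiplication and on the left through $\sigma$. Since forms commute, $\sigma(T)$ commutes with $a(y)$, so $M$ is a differential $T$-bimodule. The complex of $M$-valued forms in $z$, twisted by $\ad a$, is $\Gamma(P\otimes\sht)$, because $\sigma(a)=b$. On it $\|\ad a\|\leq r_0+4R$.

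By Lemma \ref{l:tan} for $M$, there is a closed derivation $\chi\colon T\to M$ of degree $-1$ such that $\eta'=\chi a$ is cohomologous to $\eta$. Write $\epsilon\eta'=1+D\zeta$. For $\psi\in\shc$, the Leibniz rule gives
\[
D(\chi\psi)+\chi(D\psi)=\eta'\psi-\sigma(\psi)\eta' ,
\]
where $D$ also denotes the differential of $P\otimes\sht$. Apply $\epsilon$, and set
\[
h_1\psi=\epsilon(\chi\psi)-\zeta\psi,\qquad K_1\psi=\epsilon(\sigma(\psi)\eta').
\]
We get $[D,h_1]=1-K_1$. By \eqref{eq:sig}, $K_1$ is bounded from any radius $r>r_0$ to any radius $r'<R$. We take $h_0=Jh_1I$, so that $K_0=JK_1I$.

It remains to see that $\chi$ is tame. We have
\[
\chi f_k=\sum_{j=1}^k\pm f_k(\Pi b,\dots,\Pi b,\chi x,x,\dots,x),
\]
with $\chi x$ in the $j$-th place. In a $C^m$-norm, the $j$-th term is at most $Cj^m(r_0/r)^j\|f_k\|r^k$. The sum over $j$ is at most $C\|f_k\|r^k$. In $[\nu,\chi]f_k$, the terms in which $\nu$ acts on one of the last $k-j$ arguments cancel. In the others, either $\chi x$ is replaced by $[\nu,\chi]x$, or one of the first $j-1$ arguments is replaced by $\sigma(\nu x)$. For each $j$ they contribute at most $Cj^{m+1}(r_0/r)^j\|\nu\|_r\|f_k\|r^k$, which is again summable.

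(ii) Define a chain map $\pi\colon\shc\to\Hom(P_0,\Delta_*\sha_X)$ by $\pi(\psi)=\epsilon\circ\sigma(\psi)|_{P_0}$. On cohomology $K_1$ is the identity. It also factors through $\pi$, since $\eta'$ is cohomologous to $\eta$. So $\pi$ is injective on cohomology.

The composite of \eqref{eq:hkr}, $\phi\mapsto\phi(a)$ and $\pi$ is a morphism of cohesive modules on $X$. It sends $v_1\wedge\dots\wedge v_k$ to the antisymmetrization of $\epsilon\circ v_1(b)\cdots v_k(b)$, where the $v_j$ differentiate in $z$. Let $b^0$ be the part of $b$ of form degree $0$. The operator induced by $v(b^0)$ on the cohomology of a fibre is invariant under local homotopy equivalences. So for $P_0$ we may compute it on the Koszul complex, where it is contraction with $\pm v$ on $\Lambda T_z^*X$. On fibres the composite is therefore the duality $\Lambda T_zX\simeq(\Lambda T_z^*X)^*$, up to nonzero factors. By (B3) it is a quasi-isomorphism. Hence so are $\pi$ and $\phi\mapsto\phi(a)$.
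\end{proof}

\subsection*{Perturbations}

For $\mu\in\g^1$ put $Q=Q_0+\mu$ and $\delta_\mu=[Q,\cdot]$. By a \emph{Maurer--Cartan element} we mean an element $\mu$ of $\hbar\g^1\hh$ or of $\hbar\g^1\hh[\varepsilon]/(\varepsilon^2)$ such that $Q^2=0$.

\begin{proposition}\label{p:red}
There are a finite-dimensional graded space $H$ and power series in $\mu$
\[
i(\mu)\colon H\to\g,\quad p(\mu)\colon\g\to H,\quad h(\mu)\colon\g\to\g,\quad d_H(\mu)\colon H\to H,
\]
whose $k$-linear terms have norm at most $C^{k+1}|\mu_1|_r\cdots|\mu_k|_r$ for $\|\cdot\|_r$, with the following property. If $\mu$ is a Maurer--Cartan element, then $d_H^2=0$, the maps $i$ and $p$ are chain maps, $pi=1$, and $1-ip=[\delta_\mu,h]$.
\end{proposition}

\begin{proof}
We have $[\mu,\nu]x=\mu(\nu x)\pm\nu(\mu x)$. By \eqref{eq:der}, the second term is an operator in $\nu$ of norm at most $|\mu|_r$. As $h_0$ is tame, the operator $K=1-[\delta_\mu,h_0]$ is affine in $\mu$ and satisfies $\|K-K_0\|\leq C|\mu|_r$.

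The operator $K_0$ is compact for $\|\cdot\|_r$, since it improves the radius and $A$ is finite-dimensional. Its generalized eigenvectors with nonzero eigenvalue lie in $\g$, so its nonzero spectrum does not depend on $r$. The identity $(t-K_0)^{-1}=t^{-1}+t^{-1}K_0(t-K_0)^{-1}$ shows that its resolvent is bounded uniformly in $r$.

Let $e(\mu)$ be the Riesz projector of $K$ for a small circle around $1$, and let $H=\im e(0)$. Put $Z=e(\mu)e(0)+(1-e(\mu))(1-e(0))$ and
\[
i=Z|_H,\quad p=e(0)Z^{-1},\quad h=h_0(1-K+e)^{-1}(1-e),\quad d_H=p\,\delta_\mu\,i .
\]
Neumann series give the estimates; for $d_H$, use a smaller radius for $p$ than for $i$. We have $pi=1$ and $ip=e$. If $Q^2=0$, then $\delta_\mu$ commutes with $K$ and hence with $e$. The remaining identities follow.
\end{proof}

\section{Models and modules}\label{s:mod}

Fix a quantization and its Dolbeault algebra.

\begin{definition}
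A \emph{model} of the quantization is a derivation $Q=Q_0+\mu$, where $\mu\in\hbar\g^1\hh$ and $Q^2=0$, for which there is $a_\hbar\in\shc^1\hh$ with
\begin{equation}\label{eq:model}
a_\hbar\equiv a\bmod\hbar,\qquad Qa_\hbar+\mm(a_\hbar)=0 .
\end{equation}
The model \emph{converges at radius $r$} if $\mu$ is a convergent series for $\|\cdot\|_r$.
\end{definition}

Equation \eqref{eq:model} says that $a_\hbar$ is a curved $A_\infty$-morphism from $(A\hh,Q)$ to the Dolbeault algebra. Convergence at radius $r$ implies that the $m_k$ are holomorphic on a common disc and are $O(r^{-k})$ there.

\begin{lemma}\label{l:orbit}
Models exist, and they form one orbit under conjugation by $\exp(\hbar\g^0\hh)$.
\end{lemma}

\begin{proof}
Suppose that $Q^2\equiv\hbar^k\nu$ and $Qa_\hbar+\mm(a_\hbar)\equiv\hbar^k\zeta$ modulo $\hbar^{k+1}$. The Bianchi identities give $\delta_0\nu=0$ and $D\zeta=\nu a$. So $(\nu,\zeta)$ defines a cocycle of the cone of $I$. This cone is acyclic, and a primitive corrects $(Q,a_\hbar)$ at order $k$. This proves existence.

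If two solutions first differ by $\hbar^k(\nu,\zeta)$, then $\delta_0\nu=0$ and $\nu a+D\zeta=0$. So $\nu=-\delta_0\xi$ and $\zeta=\xi a+D\gamma$ for some $\xi$ and $\gamma$. The difference is removed by the automorphism $\exp(\hbar^k\xi)$ and the gauge transformation $1+\hbar^k\gamma$ of $a_\hbar$. Conversely, a conjugate of a model is clearly a model.
\end{proof}

By Proposition \ref{p:par}(ii), the same argument shows that a model determines the Dolbeault algebra up to gauge equivalence. Give $\shc\hh$ the differential $D=Q+\dd+[a_\hbar,\cdot]_\star$. The maps
\begin{equation}\label{eq:zig}
\g\hh[-1]\longrightarrow\shc\hh\longleftarrow\Gamma(X;\shl)\hh[-1],
\end{equation}
given by $\nu\mapsto\nu a_\hbar$ and $\phi\mapsto\phi(a_\hbar)$, are quasi-isomorphisms, because they are so modulo $\hbar$. Thus, for every model,
\begin{equation}\label{eq:HH}
H^k(\g\hl,\delta_\mu)\simeq H^{k+1}(X;\K).
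\end{equation}

The rest of this section explains how a model describes modules. It is not used in the proof of Theorem \ref{th:main}.

A \emph{twisted complex of radius $r<R$} consists of a finite-dimensional graded space $E$ and an element $b\in(\End E\otimes A)^1\hh$, whose constant term has projective norm less than $r$, with $\sum m_k(b,\dots,b)=0$. Twisted complexes form an $A_\infty$-category in the usual way, with morphism spaces $\Hom(E,E')\otimes A\hh$. Let $D^b_{\rm coh}$ be the bounded derived category of right modules with coherent cohomology over the quantization.

\begin{proposition}\label{p:mod}
The cohomology category of twisted complexes of radius $r$ embeds fully faithfully in $D^b_{\rm coh}$. Each object of $D^b_{\rm coh}$ is a direct summand of an object of the image as soon as $r$ exceeds a bound which does not depend on $R$, $\lambda$ or the model.
\end{proposition}

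\begin{proof}
Call $\beta\in(\End E\otimes\sha)^1\hh$ \emph{flat} if $\mm(\beta)=0$. To a flat $\beta$ attach the complexes $E\otimes\sha_{U_i}\hh$ with differential $f\mapsto\dd f+\beta\star f\pm f\star\beta_i$. They are complexes of right $\shw_i$-modules through $\Psi_i$, and the $g_{ij}$ glue them. Locally, $\beta$ can be made holomorphic and of form degree $0$ in the flat gauge: use (B1) at order $0$ and the Dolbeault lemma at higher orders. So these complexes are Dolbeault resolutions of finite free complexes. It follows that the complex $\Hom(E,E')\otimes\sha\hh$, twisted by $\beta$ and $\beta'$, computes ${\rm RHom}$.

By \eqref{eq:model}, $b\mapsto a_\hbar(b)$ is an $A_\infty$-functor from twisted complexes to flat elements. On morphisms it is a quasi-isomorphism modulo $\hbar$, by Lemma \ref{l:tan} for the bimodule $\Hom(E,E')$. This proves the first assertion.

An object of $D^b_{\rm coh}$ is locally a finite free complex \cite{KS}. Tensor a flat resolution of it with the $\sha_{U_i}\hh$, and glue by the $g_{ij}$. This gives a module with a flat superconnection over the Dolbeault algebra. Its part of form degree $0$ is a locally perfect complex over a soft sheaf of rings on a compact space. It is therefore quasi-isomorphic to a bounded complex of finitely generated projective modules \cite[Exp.~II, \S2.3]{SGA}. In this situation, since forms are flat over functions, Block's theorem \cite[\S3.2]{Bl} transfers the superconnection to the projective complex. Adding a summand as in Lemma \ref{l:ker}, we get a flat $\beta$.

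If $r>12\|\beta(0)\|$, the proof of Lemma \ref{l:gauge} puts $\beta(0)$ in the form $a(b_0)$ with $\|b_0\|<r$. The argument of Lemma \ref{l:orbit}, with the bimodule $\End E$, lifts $b_0$ to a twisted complex $b$ such that $a_\hbar(b)$ is gauge equivalent to $\beta$.
\end{proof}

\section{Cyclic forms}\label{s:forms}

Introduce a second letter $dx$, of degree $2$. For $q\geq1$, let $\Omega^q_{\rm nc}$ be the space of series in $x$ and $dx$ in which $dx$ occurs $q$ times. Such a series has a multilinear form on $A$ for each word, and $\|\cdot\|_r$ is the sum of their norms weighted by $r^{\rm length}$. Let $\tO^q$ be the quotient obtained by allowing a letter $x$ to move from one end of a word to the other. Let $\Omega^q$ be the quotient by all rotations. It is the space of coinvariants of $\Z/q$ in $\tO^q$, hence a direct summand of $\tO^q$.

For $\nu\in\g$, let $\iota_\nu$ be the derivation with $x\mapsto0$ and $dx\mapsto\nu x$, and let $L_\nu=[\iota_\nu,d]$. The usual Cartan identities hold on $\bigoplus\Omega^q$.

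There are local versions of these spaces, which are soft sheaves on $X$ and which we underline. They are formed by finite sums of words in $\alpha$ and $d\alpha$. The coefficients are the multilinear forms $\int\phi(f_1,\dots,f_{k-1})f_k$, with $\phi\in\shl$, on compactly supported sections of $\sha_X$. By integration by parts, this class of forms is stable under permutations and under $L_{\uQ}$.

The substitution $\alpha=a_\hbar$ defines a map $a_\hbar^*$ from global sections of the local versions to the previous spaces. It commutes with $d$, and by \eqref{eq:model} it intertwines $L_{\uQ}$ and $L_Q$.

\begin{lemma}\label{l:forms}
{\rm(i)} There is an exact sequence
\[
0\to\tO^{q+1}[1]\to\Omega^q_{\rm nc}\to\tO^q\to0,
\]
whose first map is $\gamma\,df\mapsto\pm[\gamma,f]$. It commutes with Lie derivatives and substitutions. It is split by maps whose norms grow polynomially with the length of words.

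{\rm(ii)} There is a bounded operator $\mathsf s$ on $\Omega^q_{\rm nc}$ with $[L_{Q_0},\mathsf s]=-1$ and $\|[L_\mu,\mathsf s]\|\leq C|\mu|_r$.

{\rm(iii)} At $\hbar=0$, the map $\nu\mapsto\int(\nu a)\,da$ equals $\nu\mapsto\int(\nu x)\,dx$. It is an isomorphism of complexes $\g[n-3]\simeq\tO^1$.

The sequence in {\rm(i)} and the contraction in {\rm(ii)} also exist for the local versions.
\end{lemma}

\begin{proof}
(i) Fix a cyclic word with a chosen first $dx$, preceded by a block of $k$ letters $x$. The word can be cut at $k+1$ places in this block, and there are $k$ ways to turn a letter of the block into $dx$. On these terms the sequence is the augmented chain complex of a segment with $k$ edges. Naturality is clear from the formula for the first map.

(ii) If a word begins with $x$, let $\mathsf s$ put $1\in A$ in place of this letter. Otherwise let $\mathsf s$ be zero. The equation $a=x-G(a^2)$ and $Ga=0$ give $\mathsf s(a)=1$ and $\mathsf s(da)=0$. Hence $\mathsf s(L_{Q_0}x)=-x$ and $\mathsf s(L_{Q_0}dx)=-dx$. In the commutator of $\mathsf s$ with a Lie derivative, the terms in which the latter acts after the first letter cancel. Both assertions follow.

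(iii) The map is a chain map because $\int$ is a closed trace. As $\omega^{n/2}$ has constant length, the pairing $\int fg$ is represented in $L^2$ by a multiple of an antiunitary operator, which exchanges $\db$ and $\pm\db^*$. So the pairing is nondegenerate on $A$, and $\im G$ is orthogonal to $A+\im G$. Finally, $\nu a-\nu x$ and $da-dx$ take their values in $\im G$.
\end{proof}

\begin{lemma}\label{l:comp}
The map $a_\hbar^*\colon\Gamma(X;\uO^q)\hh\to\Omega^q\hh$ is a quasi-isomorphism. At $\hbar=0$, the cohomology of $\Omega^q$ lies in degrees $[2q-n,2q+n]$, and it has dimension at most $1$ in degree $2q-n$.
\end{lemma}

\begin{proof}
It suffices to work at $\hbar=0$. The map $\phi\mapsto\int\phi(\alpha)\,d\alpha$ identifies the local version of $\tO^1$ with $\shl[n-3]$. By Lemmas \ref{l:tan} and \ref{l:forms}(iii), $\psi\mapsto\int\psi\,da$ is a quasi-isomorphism from $\shc[n-2]$ to $\tO^1$. So the assertions for $\tO^1$ follow from Proposition \ref{p:par}(ii) and \eqref{eq:hkr}. Lemma \ref{l:forms}(i) and (ii) give natural isomorphisms $H^k(\tO^q)\simeq H^{k+2}(\tO^{q+1})$. We conclude by induction on $q$ and by taking coinvariants.
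\end{proof}

\begin{lemma}\label{l:eq}
The complex $(\uO^q\hl,L_{\uQ})$ has a single cohomology sheaf, in degree $2q-n$. It is the constant sheaf $\K_Xe_q$, where, in each flat gauge,
\[
e_q=\frac{\hbar^{-n/2}}{q!}\int(d\alpha)^{\star q}.
\]
Moreover $(\partial_\hbar-\hbar^{-2}L_{\xi_i})e_q=0$, and $\iota_1e_q=e_{q-1}$ for $q\geq2$.
\end{lemma}

\begin{proof}
Integration by parts shows that $\int$ is a trace for \eqref{eq:leib}. So, in a flat gauge, $\phi\mapsto\int\phi(\alpha)\star d\alpha$ is an isomorphism of complexes, and Lemma \ref{l:loc} computes the cohomology for $q=1$. Put $o_q=\int(d\alpha)^{\star q}$. Before passing to a quotient, $L_{\uQ}o_q=\int[(d\alpha)^{\star q},\alpha]$. Hence the connecting isomorphism of Lemma \ref{l:forms}(i) sends $o_q$ to $\pm o_{q+1}$. Since $o_q$ is invariant under rotations, it generates the lowest cohomology sheaf of $\uO^q\hh$ over $\C\hh$. The other cohomology sheaves are torsion.

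The formula for $\iota_1e_q$ is immediate. The other formula follows from $\int\vartheta f=(\hbar^2\partial_\hbar-\hbar n/2)\int f$.

It remains to glue the $e_q$. On $U_{ij}$ the cocycle $\xi_i-\xi_j$ is locally exact over $\K$, by Lemma \ref{l:loc}. So the operators $\partial_\hbar-\hbar^{-2}L_{\xi_i}$ agree on cohomology sheaves. The ratio of two local generators $e_q$ is therefore independent of $\hbar$. It equals $1$ at $\hbar=0$, where $o_q$ is globally defined and has a nonzero class.
\end{proof}

We also need finite-dimensional models of these complexes, depending analytically on $\mu$. An \emph{analytic operator} is a power series $S(\mu)$ of operators with the following property: for each $r<R$ there are $r'<R$ and $C$ such that its $k$-linear term has norm at most $C^{k+1}\prod\|\mu_j\|_{r'}$ from $\|\cdot\|_{r'}$ to $\|\cdot\|_r$. Identify two analytic operators if they agree at all Maurer--Cartan elements. We get an additive category in which the ring $\End(\C)$ is local.

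\begin{lemma}\label{l:min}
In this category, each complex $F=(\Omega^q\oplus\dots\oplus\Omega^{q'},\,d+L_Q)$ is homotopy equivalent to a bounded complex $F_{\min}$ of finite-dimensional spaces whose differential vanishes at $\mu=0$.
\end{lemma}

\begin{proof}
Consider the complexes which are homotopy equivalent to bounded complexes of finite-dimensional spaces. This class is stable under cones. It is stable under direct summands, since the homotopy category of finite free complexes over a local ring is idempotent complete.

It contains $\tO^1$. Indeed, under the isomorphism of Lemma \ref{l:forms}(iii), $L_\mu$ is the derivation $\mu$ plus an operator of norm $O(|\mu|_r)$, so the proof of Proposition \ref{p:red} applies. It contains $\Omega^q_{\rm nc}$, because $[L_Q,\mathsf s]$ is invertible. By Lemma \ref{l:forms}(i) it contains all the $\tO^q$, hence the $\Omega^q$, hence $F$. Over a local ring we may finally split off the contractible summands.
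\end{proof}

\section{Periods}\label{s:per}

Put $l=n+4$ and $w=2l-n$. With the differential $d+L_Q$, consider
\[
F^k=\Omega^k\oplus\dots\oplus\Omega^{l+k}\quad(k=1,2,3),\qquad S=\Omega^l\oplus\Omega^{l+1}\oplus\Omega^{l+2}\subset F^2 .
\]
By Lemma \ref{l:comp}, the natural maps $j\colon F^{k+1}\to F^k$ induce isomorphisms of the minimal complexes in degrees $w-1$, $w$ and $w+1$. Let $V$ be the term of degree $w$ of $F^2_{\min}$.

Let $\mu$ be a Maurer--Cartan element, and let $v$ be $\partial_\hbar$ or $\varepsilon\partial_\varepsilon$. The Cartan identities show that
\[
\nabla_v=j\circ v-\iota_{v\mu}\colon F^{k+1}\to F^k
\]
is a chain map, and that $\nabla_v\nabla_{v'}=\nabla_{v'}\nabla_v$ from $F^3$ to $F^1$. On $F^2_{\min}$, in the three degrees above, $j^{-1}\nabla_v$ takes the form $v+\Gamma(\mu;v\mu)$. Here $\Gamma$ is analytic in $\mu$ and linear in its second argument.

This operator commutes with the differential $d_{\min}$. So $d_{\min}$ satisfies a homogeneous linear differential equation in $\hbar$. It vanishes at $\hbar=0$, and is therefore zero between these degrees. Hence $H^w(F^2)$ is the free module generated by $V$, and it carries the flat connection $v+\Gamma(\mu;v\mu)$, which we still denote by $\nabla_v$.

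\begin{lemma}\label{l:GM}
For a model, $a_\hbar^*$ induces an isomorphism $V\hl\simeq H^{\rm even}(X;\K)$ under which $\nabla_{\partial_\hbar}=\partial_\hbar\pm\kappa$. The map $H^k(S\hl)\to H^k(F^2\hl)$ is injective for all $k$. For $k=w$ its image is $H^0(X;\K)$.
\end{lemma}

\begin{proof}
Let $\underline F$ be the local version of $F^1$, $F^2$ or $S$, over $\K$, and let $\underline F_{\geq q}$ be the subcomplex of forms with at least $q$ letters $d\alpha$. By Lemma \ref{l:eq}, the lowest cohomology sheaf of $\underline F_{\geq q}$ is $\K_Xe_q$. We obtain morphisms $\K_X[n-2q]\to\underline F_{\geq q}\to\underline F$ in the derived category, and their sum is an isomorphism. So
\begin{equation}\label{eq:split}
H^k(X;\underline F)=\textstyle\bigoplus_qH^{k+n-2q}(X;\K)\,e_q .
\end{equation}
With Lemma \ref{l:comp}, this proves everything except the formula for $\nabla$.

On the local complexes, the connection is $\partial_\hbar+\iota_{\partial_\hbar\mm}$. It lowers $q$ by at most one. It has no component from the summand $e_q$ to a summand $e_{q'}$ with $q'>q$, since negative Ext groups between sheaves vanish. Its component from $e_q$ to $e_{q-1}$ is contraction with the class of $\partial_\hbar\mm$. This is the product with $\pm\kappa$, because $\iota_1e_q=e_{q-1}$.

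The component from $e_q$ to $e_q$ is a morphism of sheaves, so it can be computed on $U_i$. There, by \eqref{eq:xi}, the connection equals $\partial_\hbar-\hbar^{-2}L_{\xi_i}+\hbar^{-2}[d+L_{\uQ},\iota_{\xi_i}]$. By Lemma \ref{l:eq}, this component is $\partial_\hbar$.

Finally we compare the two connections. For $\zeta\in\shc\hh$, let $\iota_\zeta$ be the operator which replaces one $d\alpha$ by $\zeta$, in all possible ways, and applies $a_\hbar^*$ to the other letters. Then
\begin{equation}\label{eq:iota}
[L_Q,\iota_\zeta]=\pm\iota_{D\zeta},\qquad\iota_{\nu a_\hbar}=\iota_\nu a_\hbar^*,\qquad\iota_{\phi(a_\hbar)}=a_\hbar^*\iota_\phi .
\end{equation}
Take $\zeta=\partial_\hbar a_\hbar$. Then $[d,\iota_\zeta]=[\partial_\hbar,a_\hbar^*]$, and differentiating \eqref{eq:model} gives $D\zeta=-(\partial_\hbar\mu)a_\hbar-(\partial_\hbar\mm)(a_\hbar)$. Hence $\iota_\zeta$ is a homotopy between $\nabla a_\hbar^*$ and $a_\hbar^*\nabla$.
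\end{proof}

By Lemmas \ref{l:comp} and \ref{l:GM}, $S_{\min}$ begins in degree $w$, with a line. Fix a generator $s_0$ of this line, and let $s(\mu)\in V$ be its image under $S_{\min}\to F^2_{\min}$.

\begin{definition}
For any $\mu\in\hbar\g^1\hh$, Maurer--Cartan or not, define $U(\mu)\in\End(V)\hh$ by $\partial_\hbar U=U\,\Gamma(\mu;\partial_\hbar\mu)$ and $U|_{\hbar=0}=1$. Set
\[
\Per(\mu)=U(\mu)s(\mu),\qquad B(\mu)\nu=U(\mu)\bigl(ds(\mu)\nu+\Gamma(\mu;\nu)s(\mu)\bigr).
\]
\end{definition}

Note that $B(\mu)$ is $\C\hh$-linear in $\nu$.

\begin{proposition}\label{p:per}
{\rm(i)} There is $\theta\in H^2(X;\K)$ with $\partial_\hbar\theta=\pm\kappa$. There is an isomorphism $V\simeq H^{\rm even}(X;\C)$ under which $\Per(\mu)$ is a nonzero $\K$-multiple of $e^\theta$ for every model.

{\rm(ii)} Let $Q_0+\mu$ be a model and let $\nu\in\hbar\g^1\hh$ be a $\delta_\mu$-cocycle. Then $d\Per(\mu)\nu=B(\mu)\nu$. This vector lies in $\K e^\theta$ if and only if $\nu$ is a coboundary over $\K$.
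\end{proposition}

\begin{proof}
(i) The flat sections of $V\hl$ form the space $U^{-1}V$, so they span $V\hl$. In the description of Lemma \ref{l:GM}, one of them has a nonzero component in $H^0$. That component is constant, and we normalize it to be $1$. Call its component in $H^2$ $-\theta$. Flatness gives $\partial_\hbar\theta=\pm\kappa$, and the flat sections are the $e^{-\theta}c$ with $c\in H^{\rm even}(X;\C)$.

Sending $c$ to the value of this section at $\hbar=0$ identifies $H^{\rm even}(X;\C)$ with $V$. This identification takes place in the local complex, and $a_\hbar^*$ is fixed modulo $\hbar$. So it does not depend on the model. Since $H^w(S\hl)\neq0$, the element $s_0$ is a cocycle, and $s(\mu)$ is a nonzero multiple of $1=e^{-\theta}e^\theta$.

(ii) Consider the Maurer--Cartan element $\mu+\varepsilon\nu$. By flatness, the matrix $U\nabla_{\varepsilon\partial_\varepsilon}U^{-1}-\varepsilon\partial_\varepsilon$ does not depend on $\hbar$. It vanishes at $\hbar=0$, so it is zero. This gives the first assertion, and $\varepsilon B(\mu)\nu=U\nabla_{\varepsilon\partial_\varepsilon}s$.

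We claim that $s_0$ is still a cocycle. Its differential is $\varepsilon c$, where $c$ is a cocycle of $S_{\min}$ at $\mu$. The image of $c$ in $F^2_{\min}$ is zero, since $d_{\min}$ vanishes there in degree $w$. By the injectivity in Lemma \ref{l:GM}, $c$ is a coboundary over $\K$. As $s_0$ is a cocycle at $\mu$, this means $c=0$.

So $s$ is represented by a cocycle $\gamma+\varepsilon\gamma'$ of $S$, and $\nabla_{\varepsilon\partial_\varepsilon}s$ by $\varepsilon(\gamma'-\iota_\nu\gamma)$. In the decomposition \eqref{eq:split}, the class of $\gamma$ is $fe_l$ with $f\in\K^\times$. The class of $\gamma'-\iota_\nu\gamma$ lies in $H^0e_l\oplus H^2e_{l-1}$. By \eqref{eq:zig} and \eqref{eq:iota}, its second component is $\pm f[\nu]e_{l-1}$, where $[\nu]$ is the image of $\nu$ under \eqref{eq:HH}. This proves the second assertion.
\end{proof}

Write $\|\cdot\|_{\rho,r}$ and $|\cdot|_{\rho,r}$ for the norms of series in $\hbar$ built on $\|\cdot\|_r$ and $|\cdot|_r$. A power series in $\mu\in\hbar\g^1\hh$ is \emph{admissible} if its $k$-linear term, evaluated on $\mu_1,\dots,\mu_k$, satisfies two conditions:
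\begin{enumerate}
\item[(a)] its order is at least the sum of the orders of the $\mu_j$;
\item[(b)] its norm is at most $C^{k+1}\prod|\mu_j|_{\rho,r}$, uniformly for small $\rho$.
\end{enumerate}

\begin{lemma}\label{l:adm}
There is $r_*<R$ such that $i$, $p$, $h$, $d_H$, $\Per$ and $B$ are admissible, uniformly for $r$ in compact subsets of $(r_*,R)$.
\end{lemma}

\begin{proof}
The norm $\|\cdot\|_\rho$ is submultiplicative. So the assertion for $i,p,h,d_H$ follows from Proposition \ref{p:red}. For $s$ and $\Gamma$ it follows from the definition of analytic operators. It remains to treat $U$. Condition (a) is clear from its expansion in iterated integrals. Let $\bar\mu=\sum|\mu_j|_r\hbar^j$, where now $\mu_j$ is the coefficient of $\hbar^j$. Then $\Gamma(\mu;\partial_\hbar\mu)$ is majorized coefficientwise by $C\,\partial_\hbar\bar\mu/(1-C\bar\mu)$, so $U$ is majorized by $1/(1-C\bar\mu)$. Polarization gives (b).
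\end{proof}

\section{Convergence on compact symplectic manifolds}\label{s:conv}

Recall that $r_0$ is fixed by Notation \ref{n:main}, while $R$ may be taken as large as we wish.

\begin{theorem}\label{th:main}
Let $X$ be a compact complex symplectic manifold, and let $2r_0\leq r<R$.

{\rm(i)} The canonical quantization of $X$ has a model which converges at radius $r$.

{\rm(ii)} An arbitrary quantization of $X$ has such a model if and only if its class $\kappa$ belongs to $H^2(X;\C)\otimes\C\{\hbar\}[\hbar^{-1}]$.

{\rm(iii)} Two such models of one quantization are conjugate by an automorphism $g\equiv{\rm id}$ for which $gx$ is a convergent series at any prescribed radius $r'<r$.
\end{theorem}

We isolate the estimate which makes Newton's method converge. Given an integer $N\geq1$, put $M_0=12N$ and $M_{j+1}=\lfloor3M_j/2\rfloor$.

\begin{lemma}\label{l:newton}
Let $y_j\in\hbar\,T(A)[\hbar]$, and let $y_*$ be the part of $y_0$ of degree at most $N$ in $\hbar$. Suppose that $y_{j+1}-y_j$ has order at least $M_j-2N$. Suppose also that there are $c,C,\rho_*>0$ and $1\leq r_1<r_2<R$ such that, for all $j$, all $\rho\leq\rho_*$ and all $r\in[r_1,r_2]$,
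\begin{equation}\label{eq:hyp}
|y_j-y_*|_{\rho,r}\leq c\rho^N\quad\Longrightarrow\quad\|y_{j+1}-y_j\|_{\rho,r}\leq C\rho^{-2N}.
\end{equation}
Then the $\hbar$-adic limit of the $y_j$ is convergent at radius $r_1$.
\end{lemma}

\begin{proof}
Put $t_j=r_1+2^{-j}(r_2-r_1)$. We construct decreasing numbers $\rho_j$ such that
\[
|y_j-y_*|_{\rho_j,t_j}\leq(1-2^{-j-1})\,c\rho_j^N .
\]
As $y_j-y_*$ has order greater than $N$, this holds for $j=0$ if $\rho_0$ is small, and it persists when $\rho_j$ is decreased. Let $\rho_{j+1}=\tau\rho_j$ with $\tau\leq1$. By \eqref{eq:hyp} and the Cauchy estimate,
\[
|y_{j+1}-y_j|_{\rho_{j+1},t_{j+1}}\leq C'2^j\rho_j^{-2N}\tau^{M_j-2N},
\]
where we may assume $C'\geq c$. The induction goes through if we take $\tau^{M_j-3N}=4^{-j-1}c\,\rho_j^{3N}/C'$.

The numbers $L_j=-\log\rho_j$ then satisfy $L_{j+1}\leq L_j+C''(j+1+L_j)/M_j$. Since $M_j$ grows geometrically, they are bounded. So $\rho=\inf\rho_j$ is positive, and the $y_j$ are bounded for $\|\cdot\|_{\rho,r_1}$.
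\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Assertion (i) follows from (ii) and Proposition \ref{p:can}.

\medskip\noindent
(ii) (a) \emph{Necessity.} Suppose that a model converges at radius $r$. The conditions of Notation \ref{n:main} remain true with $r$ in place of $R$, so we may make this replacement. Lemma \ref{l:adm} then shows that $\Per(\mu)$ is convergent. By Proposition \ref{p:per}(i), $\theta$ is the quotient of its component in $H^2$ by its component in $H^0$. So $\theta$ and $\kappa$ are convergent.

\medskip\noindent
(ii) (b) \emph{The equations.} Suppose that $\kappa$ is convergent. Choose $L$ such that $\varpi=\hbar^Le^\theta$ lies in $V\otimes\C\{\hbar\}$. Define admissible maps
\[
f(\mu)=\Per(\mu)\wedge\varpi,\qquad B'(\mu)\nu=B(\mu)\nu\wedge\varpi,
\]
\[
E(\mu)=(d_H,B'i)\colon H^1\to H^2\oplus\Lambda^2V ,
\]
where $H^k$ is the part of degree $k$ of the space $H$ of Proposition \ref{p:red}. For every model, Proposition \ref{p:per} gives three facts: $f(\mu)=0$; $df(\mu)=B'(\mu)$ on cocycles of positive order; and a cocycle is killed by $B'(\mu)$ if and only if it is exact over $\K$. In particular $\ker E=d_HH^0$ over $\K$. By \eqref{eq:HH}, the ranks over $\K$ of the three matrices $d_H|_{H^0}$, $d_H|_{H^1}$ and $E$ are the same for all models.

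Fix a model $Q_0+\mu_0$. In each of the three matrices choose a minor of maximal size which is nonzero at $\mu_0$. Let $\Xi(\mu)$ be the product of these minors, and let $N\geq1$ bound the order of $\Xi(\mu_0)$. If $Y$ is one of the matrices, let $Y^\dagger$ be the inverse of the chosen submatrix, completed by zeros. For $\mu\equiv\mu_0\bmod\hbar^{N+1}$, the matrix $Y^\dagger$ is defined and has order at least $-N$. If moreover $Q_0+\mu$ is a model, then $YY^\dagger Y=Y$. Consequently the operator
\[
\tilde h=h+i\,d_H^\dagger\,p
\]
satisfies $\delta_\mu\tilde h\,\delta_\mu=\delta_\mu$ on $\g^0\hl$ and on $\g^1\hl$.

\medskip\noindent
(ii) (c) \emph{One step.} Let $Q=Q_0+\mu$ be such a model, and let $M\geq12N$. Write $\mu=y+\nu$, where $y$ is the part of degree less than $M$ in $\hbar$. With all operators evaluated at $\mu$, put
\[
\nu_1=\tilde h\,\delta_\mu\nu,\qquad\zeta=\nu-\nu_1,\qquad\nu_2=iE^\dagger(0,B'\zeta).
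\]
Then $\zeta$ is a cocycle of order at least $M-N$. Since $\zeta-ip\zeta$ is exact, $(0,B'\zeta)=Ep\zeta$. Hence $\nu_2$ is a cocycle of order at least $M-2N$ with $B'\nu_2=B'\zeta$.

So $\zeta-\nu_2$ is exact over $\K$. It equals $\delta_\mu\xi$, where $\xi=\tilde h(\zeta-\nu_2)$ has order at least $M-3N$. The new model $e^\xi Qe^{-\xi}=Q_0+\mu'$ satisfies
\begin{equation}\label{eq:step}
\mu'\equiv\mu-\delta_\mu\xi=y+\nu_1+\nu_2\mod\hbar^{2M-5N}.
\end{equation}

To this precision, $\nu_1$ and $\nu_2$ depend only on $y$. Indeed, with all operators now evaluated at $y$, put
\[
\Theta_1=-\tilde h\bigl((Q_0+y)^2\bigr),\qquad\Theta_2=-iE^\dagger\bigl(0,\,f(y)+df(y)\Theta_1\bigr).
\]
We have $(Q_0+y)^2=-\delta_\mu\nu+\nu^2$, and $Y^\dagger(\mu)-Y^\dagger(y)$ has order at least $M-2N$. So $\nu_1\equiv\Theta_1\bmod\hbar^{2M-2N}$. Next,
\[
0=f(\mu)\equiv f(y)+df(\mu)\nu_1+B'(\mu)\zeta\mod\hbar^{2M},
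\]
which gives $\nu_2\equiv\Theta_2\bmod\hbar^{2M-3N}$. As $2M-5N\geq3M/2$, we may rewrite \eqref{eq:step} as
\begin{equation}\label{eq:step2}
\mu'\equiv y+\Theta_1+\Theta_2\mod\hbar^{\lfloor3M/2\rfloor}.
\end{equation}

\medskip\noindent
(ii) (d) \emph{Iteration.} Starting from $\mu_0$, perform this step with $M=M_0,M_1,\dots$. We get models $Q_0+\mu_j$, with truncations $y_j$ below degree $M_j$. The orders of the conjugating elements $\xi$ tend to infinity. So the $\mu_j$ and the $y_j$ have a common $\hbar$-adic limit, which is a model. By \eqref{eq:step}, $y_{j+1}-y_j$ has order at least $M_j-2N$.

We check \eqref{eq:hyp} on an interval $[r_1,r_2]$ with $\max(r,r_*)<r_1<r_2<R$. Let $c_0\hbar^{N_0}$, with $N_0\leq N$, be the leading term of $\Xi(\mu_0)$. The series $\Xi(y_*)$ is convergent and has the same leading term. Admissible maps are bounded and Lipschitz near $0$, uniformly in $\rho$. So for $c$ and $\rho_*$ small, the hypothesis of \eqref{eq:hyp} implies
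\[
\|c_0^{-1}\hbar^{-N_0}\,\Xi(y_j)-1\|_\rho\leq1/2 .
\]
By Cramer's rule, $\|Y^\dagger(y_j)\|_\rho\leq C\rho^{-N}$. By \eqref{eq:der}, $(Q_0+y_j)^2$ is bounded. Hence $\Theta_1$ has norm $O(\rho^{-N})$ and $\Theta_2$ has norm $O(\rho^{-2N})$. By \eqref{eq:step2}, $y_{j+1}-y_j$ is a truncation of $\Theta_1+\Theta_2$, so \eqref{eq:hyp} holds. Lemma \ref{l:newton} shows that the limit converges at radius $r_1>r$.

\medskip\noindent
(iii) Let $Q$ and $Q'$ be the two models, and fix $\max(r',r_0)<r_1<r_2<r$. Form $\delta=[Q,\cdot]$, $\tilde h$ and $N$ for $Q$ as in (b). Since $Q$ is convergent, $\tilde h$ has norm $O(\rho^{-N})$ for radii in $[r_1,r_2]$.

By Lemma \ref{l:orbit} there is a formal automorphism $g\equiv{\rm id}$ with $Qg=gQ'$. For any automorphism $g\equiv{\rm id}$, put
\[
\mathcal E(g)=Q(gx)-g(Q'x),\qquad J_g\xi=\xi(gx)\quad(\xi\in\g\hh).
\]
If $|gx-x|_{\rho,t}$ is small, with $t\in[r_1,r_2]$, then $J_g$ and $J_g^{-1}$ are bounded by \eqref{eq:der}. So is $\mathcal E(g)$, because $\|gx\|_{\rho,t}\leq r$.

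Let $g$ intertwine $Q'$ and $Q$, and let $g_-$ be obtained by truncating $gx$ below degree $M$. Write $gx-g_-x=J_g\xi$. Then $\xi$ has order at least $M$, and $\mathcal E(g_-)\equiv-J_g\delta\xi\bmod\hbar^{2M}$. The element $\zeta=\xi-\tilde h\delta\xi$ is a cocycle of order at least $M-N$. So $e^{-\zeta}g$ also intertwines $Q'$ and $Q$, and
\[
e^{-\zeta}gx\equiv g_-x-J_{g_-}\tilde h\,J_{g_-}^{-1}\mathcal E(g_-)\mod\hbar^{2M-2N}.
\]
Iterate with $M=M_j$. The polynomials $y_j=g_-x-x$ satisfy the hypotheses of Lemma \ref{l:newton}, and their limit gives the required automorphism.
\end{proof}

\begin{corollary}
Let $Q(\hbar)$ be a model of the canonical quantization which converges at radius $r$.

{\rm(i)} Let $r_0<r'<r$. For every sufficiently small complex number $\hbar\neq0$, the Hochschild complex of $(A,Q(\hbar))$, formed by the cochains converging at all radii less than $r'$, has cohomology of dimension $b_k(X)$ in Hochschild degree $k$.

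{\rm(ii)} The twisted complexes of radius $r$ with convergent $b$ form a $\C\{\hbar\}$-linear category with finitely generated morphism modules. After extension of scalars to $\C\hh$, it embeds fully faithfully in $D^b_{\rm coh}$. Every formal twisted complex of radius $r$ agrees to any given order with a convergent one.
\end{corollary}

\begin{proof}
(i) The identities of Proposition \ref{p:red} are now identities between convergent series, so they hold for small numerical $\hbar$. For small $\hbar\neq0$, the ranks of $d_H$ equal its ranks over $\K$. Apply \eqref{eq:HH}.

(ii) The morphism complexes are finite free over $\C\{\hbar\}$, and $\C\hh$ is flat over this ring. So the first two assertions follow from Proposition \ref{p:mod}. The equation $\sum m_k(\hbar)(b,\dots,b)=0$ is a finite system of holomorphic equations near $(0,b(0))$. By Artin's theorem \cite{Ar}, its formal solutions are approximated to any order by convergent ones.
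\end{proof}

\begin{remarks}
(i) The factorial estimates of \cite{PS} do not by themselves imply convergence. Multiply the canonical $P_{ijk}$ by $\exp(\varphi\,c_{ijk})$, where $\varphi=\sum_{j\geq1}j!\,\hbar^j$. The new stack is defined over $\mathbf k$ and is locally equivalent to the canonical one. But the proof of Proposition \ref{p:can} shows that its class differs from the canonical class by $\pm[\omega]\,\partial_\hbar\varphi$. Since $[\omega]\neq0$ on a compact manifold, it has no convergent model.

(ii) The disc of convergence may shrink as $r$ grows, and the uniqueness statement concerns a fixed space $A$. The morphism $a_\hbar$ to the Dolbeault algebra is formal in $\hbar$, and we make no claim about its growth. Compactness is needed to define $A$, and the theorem says nothing about noncompact manifolds.
\end{remarks}

\end{document}
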